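\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.45cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[british]{babel}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\YY}{\mathbb{Y}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dint}{\mathrm{d}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\as}{as}
\DeclareMathOperator{\bd}{bd}
\DeclareMathOperator{\interior}{int}
\DeclareMathOperator{\flag}{flag}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ASL}{ASL}

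\begin{document}
\title{\bfseries Limit laws for lattice analogues\\ of random polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
The convex hull of the points of a fine lattice in a convex body is shown to obey the first-order limit laws of random polytopes. For every convex body in $\RR^d$ and every lattice, the normalized number of $k$-faces converges to a universal multiple of the affine surface area. For smooth bodies a limit theorem for weighted volumes is obtained, which covers spherical, hyperbolic and Hilbert volumes. It is also proved that the repeated removal of vertices converges to the affine normal flow. This settles the grid peeling conjecture of Eppstein, Har-Peled and Nivasch and extends it to all dimensions. Independence is replaced in the proofs by dynamics on the space of lattices.
\end{abstract}

\section{Introduction and main results}

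\subsection{Motivation and background}

Random polytopes connect probability with affine differential geometry. Let $K\subset\RR^d$, $d\geq2$, be a convex body, that is, a compact convex set with interior points. Its affine surface area is
\[
\as(K)=\int_{\bd K}H_{d-1}(x)^{\frac1{d+1}}\,\cH^{d-1}(\dint x),
\]
where $H_{d-1}$ is the generalized Gauss--Kronecker curvature. Suppose that $\Vol(K)=1$ and let $K(n)$ be the convex hull of $n$ independent uniform points in $K$. The expected number of $k$-faces satisfies
\begin{equation}\label{eq:random}
\EE f_k(K(n))=\big(c(d,k)\as(K)+o(1)\big)\,n^{\frac{d-1}{d+1}}.
\end{equation}
This holds for smooth $K$ by Reitzner \cite{Reitzner}, and for $k=0$ and arbitrary $K$ by Sch\"utt \cite{Schutt}. B\"or\"oczky, Fodor and Hug \cite{BFH} found the corresponding limit for weighted volumes. Besau and Th\"ale \cite{BT} proved a central limit theorem for weighted volumes, and by the choice of the weight they transferred it to spherical, hyperbolic and Hilbert geometries and to dual volumes. Finally, Calder and Smart \cite{CS} showed that the successive convex layers of a random sample follow the affine normal flow.

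All these proofs rely on the independence of the points. It is a long-standing theme, surveyed by B\'ar\'any \cite{Barany}, that lattice points appear to follow the same laws. In this paper a \emph{lattice} is a set $\Lambda=g\ZZ^d+z$ with $g\in\SL_d(\RR)$ and $z\in\RR^d$. Writing $[\,\cdot\,]$ for the convex hull, we put
\[
\Lambda_n:=n^{-1/d}\Lambda\qquad\text{and}\qquad K_\Lambda(n):=[K\cap\Lambda_n],\qquad n>0.
\]
Thus $\Lambda_n$ has $n$ points per unit volume, and $K_{\ZZ^d}(r^d)$ is a scaled copy of the integer hull $[rK\cap\ZZ^d]$. If $\Lambda$ is a randomly rotated and shifted copy of $\ZZ^d$, then $K_\Lambda(n)$ is the random polytope known as the randomized integer convex hull \cite{BM}.

Balog and B\'ar\'any \cite{BB91} for the disc, and B\'ar\'any and Larman \cite{BL} for balls in all dimensions, proved that the face numbers of the integer hull have the order of magnitude in \eqref{eq:random}. B\'ar\'any and Matou\v{s}ek \cite{BM} determined the order of the expected vertex number of the randomized hull for every $K$; see \cite{BB26} for a recent planar result on integer hulls. In the plane the constant was found after averaging over $r$ by Balog and Deshouillers \cite{BD}, and after averaging over translations by Huxley \cite{Huxley}. For $d\geq3$ we know of no asymptotic formula, not even for the ball and not even on average.

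\medskip
Our aim is to prove the lattice versions of the limit laws for face numbers, weighted volumes and convex layers. They hold in every dimension, for every lattice and without any averaging. They are stated in Sections \ref{sub:faces}--\ref{sub:layers} and derived from two theorems about paraboloids, which are presented in Section \ref{sec:parab}. Section \ref{sec:back} contains background material, and the proofs follow in Sections \ref{sec:proofparab} and \ref{sec:proofmain}.

\subsection{Limit theorems for face numbers}\label{sub:faces}

The lattices form the homogeneous space $\YY=\ASL_d(\RR)/\ASL_d(\ZZ)$, where $\ASL_d=\SL_d\ltimes\RR^d$. Convergence is called \emph{locally uniform in $\Lambda$} if it is uniform on compact subsets of $\YY$. The rotated and shifted copies of $\ZZ^d$ form such a subset.

\begin{theorem}\label{thm:faces}
For $d\geq2$ and $k\in\{0,\dots,d-1\}$ there is a constant $c_{d,k}\in(0,\infty)$ such that, for every convex body $K\subset\RR^d$ and every lattice $\Lambda$,
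\[
\lim_{n\to\infty}n^{-\frac{d-1}{d+1}}f_k(K_\Lambda(n))=c_{d,k}\as(K).
\]
The convergence is locally uniform in $\Lambda$.
\end{theorem}

No smoothness is assumed. For the unit ball $B_2^d$ we obtain
\[
f_k([rB_2^d\cap\ZZ^d])=\big(c_{d,k}\,d\Vol(B_2^d)+o(1)\big)\,r^{\frac{d(d-1)}{d+1}}
\]
as $r\to\infty$ through all real values. For the randomized integer hull the limit holds for every realization, and also for the expectation.

\subsection{Limit theorems for Euclidean and non-Euclidean volumes}\label{sub:vol}

Let $\mathcal K_+^2$ be the class of convex bodies with $C^2$ boundary and positive curvature.

\begin{theorem}\label{thm:volume}
For $d\geq2$ there is a constant $c_d\in(0,\infty)$ with the following property. If $K\in\mathcal K_+^2$ and if $\psi:K\to\RR$ is integrable and continuous near $\bd K$, then, locally uniformly in $\Lambda$,
\[
\lim_{n\to\infty}n^{\frac2{d+1}}\int_{K\setminus K_\Lambda(n)}\psi(x)\,\dint x=c_d\int_{\bd K}H_{d-1}(x)^{\frac1{d+1}}\,\psi(x)\,\cH^{d-1}(\dint x).
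\]
\end{theorem}

Some assumption on $K$ is needed here, since a cube can lose a volume of order $n^{-1/d}$ along its facets.

As in \cite{BT}, special weights give other geometries. In the projective models of spherical and hyperbolic space convex hulls are the Euclidean ones, and volume has the density $\psi(x)=(1\pm\|x\|^2)^{-(d+1)/2}$. Theorem \ref{thm:volume} therefore gives the spherical or hyperbolic volume missed by a grid drawn in the model. It applies equally to the Busemann and Holmes--Thompson volumes of a Hilbert geometry containing $K$, whose densities are continuous. If $o\in\interior K$, it applies to Lutwak's $j$th dual volume, whose density is a multiple of $\|x\|^{j-d}$.

\subsection{Limit theorems for convex layers}\label{sub:layers}

For $X\subset\RR^d$ let $X^{(1)}$ be the set obtained from $X$ by removing the extreme points of $[X]$. Put $X^{(0)}=X$ and $X^{(j+1)}=(X^{(j)})^{(1)}$. The \emph{layer number} $\ell(X)$ of a finite set is the least $j$ with $X^{(j)}=\emptyset$.

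The \emph{affine normal flow} $(K_t)$ moves the boundary of $K=K_0$ inwards with normal speed $H_{d-1}^{1/(d+1)}$, until the body shrinks to a point at a time $T(K)$; see Section \ref{sub:flow}. For $d=2$ it is the affine curve-shortening flow.

Eppstein, Har-Peled and Nivasch \cite{EHN} conjectured that the layers of a fine planar grid follow this flow. Rote, R\"uber and Saghafian \cite{RRS} proved this for parabolas with vertical axis. Har-Peled and Lidick\'y \cite{HL} showed that $\ell(\{1,\dots,m\}^2)$ has order $m^{4/3}$. For $d\geq3$ the best bounds for $\ell(\{1,\dots,m\}^d)$ known to us are a lower bound of order $m^{2d/(d+1)}$, which follows from \cite{GAndrews}, and an upper bound of order $m^2$ \cite{DV}.

\begin{theorem}\label{thm:layers}
For $d\geq2$ there is a constant $\alpha=\alpha_d\in(0,\infty)$ such that, for every convex body $K\subset\RR^d$, every lattice $\Lambda$ and $0\leq t<T(K)/\alpha$,
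\[
\big[(K\cap\Lambda_n)^{(\lfloor t\,n^{2/(d+1)}\rfloor)}\big]\longrightarrow K_{\alpha t}
\]
in the Hausdorff metric, as $n\to\infty$. Moreover,
\[
\lim_{n\to\infty}n^{-\frac2{d+1}}\,\ell(K\cap\Lambda_n)=T(K)/\alpha .
\]
Both limits are locally uniform in $\Lambda$.
\end{theorem}

Taking $K=[0,1]^d$, $\Lambda=\ZZ^d+(\frac12,\dots,\frac12)$ and $n=m^d$ gives the following.

\begin{corollary}
For every $d\geq2$ the sequence $m^{-2d/(d+1)}\,\ell(\{1,\dots,m\}^d)$ converges to a limit in $(0,\infty)$.
\end{corollary}

\begin{remark}
The constants $c_{d,k}$, $c_d$ and $\alpha_d$ are defined below in terms of a random lattice, and we do not evaluate them. We obtain no rates of convergence. In particular, we make no claim about a lattice analogue of the central limit theorem of \cite{BT}.
\end{remark}

\section{Two limit theorems for paraboloids}\label{sec:parab}

Write $x=(x',x_d)\in\RR^{d-1}\times\RR$ and $\pi x=x'$. Throughout,
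\[
\eps:=n^{-\frac1{d+1}},\qquad N:=n^{\frac{d-1}{d+1}}=\eps^{-(d-1)},\qquad\theta:=\tfrac{d-1}{d+1}.
\]
For a positive definite matrix $B$ let $P_B:=\{x:x_d\geq\frac12Bx'\cdot x'\}$. We write $P_\lambda$ if $B=\lambda I$, and $P:=P_1$. We use the maps
\[
S_\eps x:=(x'/\eps,\,x_d/\eps^2),\qquad s_px:=(x',\,x_d-p\cdot x'),\qquad
u^B_bx:=\big(x'+b,\;x_d+Bb\cdot x'+\tfrac12Bb\cdot b\big).
\]
The unipotent group $U_B:=\{u_b^B:b\in\RR^{d-1}\}$ preserves $P_B$, and $S_\eps$ does so as well. Note that $a_\eps:=n^{-1/d}S_\eps\in\SL_d(\RR)$.

The space $\YY$ carries a unique $\ASL_d(\RR)$-invariant probability measure $\mu$. We denote by $\Theta$ a random lattice with law $\mu$. We fix a compact set $\cC\subset\YY$, and from now on \emph{the lattice $\Lambda$ may depend on $n$, but stays in $\cC$}. This takes care of local uniformity. Constants $c,C$ may depend on $d$, $K$ and $\cC$, but not on $n$.

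Closed convex sets carry the Fell topology. If $Q$ has interior points, then $Q_m\to Q$ means that every compact subset of $\interior Q$ is eventually contained in $Q_m$, and that every compact set disjoint from $Q$ is eventually disjoint from $Q_m$.

Let $K$ be a convex body and let $f:\interior\pi K\to\RR$ be the convex function whose graph is its lower boundary. By Alexandrov's theorem (see \cite{Schneider}), for almost every $y$ there is a positive semi-definite matrix $B(y)$ such that, as $z\to0$,
\begin{equation}\label{eq:alex}
\begin{split}
f(y+z)&=f(y)+\nabla f(y)\cdot z+\tfrac12B(y)z\cdot z+o(\|z\|^2),\\
\partial f(y+z)&\subset\nabla f(y)+B(y)z+o(\|z\|).
\end{split}
\end{equation}
Let $D_+$ and $D_0$ be the sets of such $y$ with $\det B(y)>0$ and $\det B(y)=0$, respectively. We magnify $K$ at the boundary point above $y$ by the affine map
\[
A_yx:=S_\eps\,s_{\nabla f(y)}\big(x-(y,f(y))\big).
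\]
It has determinant $n$, so that $A_y\Lambda_n\in\YY$. The first theorem says that, seen from a typical curved boundary point, every lattice looks like $\Theta$.

\begin{theorem}\label{thm:local}
Suppose that $D_+$ has positive measure. Let $Y$ be uniformly distributed on $D_+$ and independent of $\Theta$. Then, as $n\to\infty$,
\[
(Y,\,A_YK,\,A_Y\Lambda_n)\overset{d}{\longrightarrow}(Y,\,P_{B(Y)},\,\Theta).
\]
\end{theorem}

The second theorem says that the layers of $\Theta$ in a paraboloid advance at a deterministic speed.

\begin{theorem}\label{thm:speed}
There is $\alpha\in(0,\infty)$ such that, whenever the integers $j=j(n)$ satisfy $j\eps^2\to\tau\in(0,\infty)$,
\[
\big[(P\cap\Theta_n)^{(j)}\big]\longrightarrow P+\alpha\tau e_d\qquad\text{in probability.}
\]
\end{theorem}

The use of Ratner's theorem for Theorem \ref{thm:local} follows Elkies and McMullen \cite{EM}, who treated a planar parabola in their work on the gaps of $\sqrt n$ modulo one; see also \cite{MS} for random lattices as local limits. The reduction of peeling to a paraboloid is taken from \cite{CS}, where the speed is found with the help of concentration inequalities for Poisson processes. These are not available for lattices. We define the speed through a moving obstacle, in the spirit of the homogenization method of Caffarelli, Souganidis and Wang \cite{CSW}, and identify it by a contact set estimate of Alexandrov--Bakelman--Pucci type.

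\section{Background material}\label{sec:back}

\subsection{Spaces of lattices}

Let $\XX=\SL_d(\RR)/\SL_d(\ZZ)$ be the space of lattices containing the origin $o$. The map $\Lambda\mapsto\bar\Lambda:=\Lambda-\Lambda$ from $\YY$ to $\XX$ is proper, and it sends $\mu$ to the invariant probability measure $\bar\mu$ on $\XX$. For $\Lambda\in\cC$ the covering radius is bounded, and non-zero vectors of $\bar\Lambda$ and of its dual lattice $\bar\Lambda^*$ have length at least $c$.

Since $a_\eps s_pa_\eps^{-1}=s_{p/\eps}$, the shears $s_p$ form the horospherical subgroup expanded by $a_\eps$. We need two classical facts, see \cite{Moore} and \cite[Proposition 2.2.1]{KM}.

\begin{lemma}\label{lem:dyn}
\begin{enumerate}
\item[(i)] Every non-compact closed subgroup of $\SL_d(\RR)$ acts ergodically on $(\XX,\bar\mu)$.
\item[(ii)] For $\chi\in L^1(\RR^{d-1})$ and $F\in C_c(\XX)$, uniformly for $\Gamma$ in compact subsets of $\XX$,
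\[
\lim_{\eps\to0}\int\chi(p)F(a_\eps s_p\Gamma)\,\dint p=\int\chi(p)\,\dint p\int F\,\dint\bar\mu .
\]
\end{enumerate}
\end{lemma}

Ratner's theorem \cite{Ratner} states that an ergodic invariant probability measure of a connected unipotent subgroup $U$ on $\YY$ is the invariant measure on a closed orbit of a closed subgroup $G\supset U$. It has the following consequence, whose planar case is in \cite{EM}.

\begin{lemma}\label{lem:rigid}
Let $B$ be positive definite. Then $\mu$ is the only $U_B$-invariant probability measure on $\YY$ with image $\bar\mu$ in $\XX$.
\end{lemma}

\begin{proof}
The linear parts of the maps in $U_B$ run through all $s_p$, so they act ergodically on $(\XX,\bar\mu)$. Hence almost every ergodic component of such a measure again has image $\bar\mu$, and we may assume ergodicity.

Let $G$ be the group given by Ratner's theorem. An orbit of $G$ projects to a set of full measure in $\XX$. Its Lie algebra $\mathfrak g$ therefore maps onto $\mathfrak{sl}_d$. The kernel is an $\mathfrak{sl}_d$-invariant subspace of $\RR^d$, and so it is $\RR^d$ or $\{o\}$. In the first case $G=\ASL_d(\RR)$ and the measure is $\mu$. In the second case $\mathfrak g$ is the graph of a cocycle $\mathfrak{sl}_d\to\RR^d$, which is a coboundary by Whitehead's lemma. Then the identity component of $G$ fixes a point of $\RR^d$. This is impossible, because $U_B$ has no fixed point.
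\end{proof}

\subsection{Lattice polytopes and geometric lemmas}

Let $\flag(Q)$ be the number of complete flags of faces of a polytope $Q$. We use two known estimates.

\begin{itemize}
\item If $Q\subset\RR^m$ is an $m$-dimensional polytope with vertices in $\ZZ^m$, then
\begin{equation}\label{eq:andrews}
\flag(Q)\leq C_m\Vol(Q)^{\frac{m-1}{m+1}}.
\end{equation}
For the number of vertices this is due to G.~E.~Andrews \cite{GAndrews}; for faces and flags see \cite{KS} and \cite{BL}.
\item (Flatness theorem \cite{KL}.) If a convex body contains no point of $\Lambda$, then for some $w\in\bar\Lambda^*\setminus\{o\}$ the function $x\mapsto w\cdot x$ varies over it by at most $C_d$.
\end{itemize}

The next lemma localizes \eqref{eq:andrews}. Its proof is the usual induction step for that inequality, applied to a subfamily of facets. For a facet $F$ of $K_\Lambda(n)$ let $w_F\in\bar\Lambda^*$ be its primitive outer normal vector.

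\begin{lemma}\label{lem:facets}
Let $\cF$ be a family of $m$ facets of $K_\Lambda(n)$ with total area $S$. Then $\sum_{F\in\cF}\|w_F\|\leq CN^{(d+1)/d}S$ and
\[
\sum_{F\in\cF}\flag(F)\leq CN\,S^{\frac{d-2}{d}}\,(m/N)^{\frac{d+2}{d^2}}\leq CN\,S^{\frac d{d+1}}.
\]
\end{lemma}

\begin{proof}
The volume of $F$ relative to the lattice in its affine hull is
\[
v_F=N^{(d+1)/d}\,\cH^{d-1}(F)/\|w_F\|\geq1/(d-1)!.
\]
This gives the first claim. The vectors $w_F$ are distinct, so the $i$th shortest has length at least $c\,i^{1/d}$. By \eqref{eq:andrews} in dimension $d-1$ and H\"older's inequality,
\[
\sum\flag(F)\leq C\sum v_F^{\frac{d-2}d}\leq C\Big(\sum v_F\|w_F\|\Big)^{\frac{d-2}d}\Big(\sum\|w_F\|^{-\frac{d-2}2}\Big)^{\frac2d}
\leq C\big(N^{\frac{d+1}d}S\big)^{\frac{d-2}d}m^{\frac{d+2}{d^2}}.
\]
Finally, the first claim gives $m^{(d+1)/d}\leq CN^{(d+1)/d}S$, that is, $m/N\leq CS^{d/(d+1)}$.
\end{proof}

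We distribute each $k$-face of a polyhedron equally among the facets containing it, and denote by $\omega_k(F)$ the total amount received by the facet $F$. Then $f_k=\sum_F\omega_k(F)$ and $0<\omega_k(F)\leq\flag(F)$.

Let $Q$ be a convex body or one of the paraboloids $P_B$, and let $\Gamma\in\YY$. Suppose that the $e_d$-axis has a lowest point $\zeta e_d$ in $[Q\cap\Gamma]$, and that it lies in the relative interior of a non-vertical facet $F$. Then we put
\[
\zeta(Q,\Gamma):=\zeta\qquad\text{and}\qquad g_k(Q,\Gamma):=\omega_k(F)/\cH^{d-1}(\pi F).
\]
Otherwise both are set to zero. Note that $P_B\cap\Gamma$ has finitely many points below each non-vertical hyperplane. Hence $[P_B\cap\Gamma]$ is the epigraph of a locally polyhedral function on $\RR^{d-1}$ with bounded facets. The same holds for each $[(P_B\cap\Gamma)^{(j)}]$.

\begin{lemma}\label{lem:cont}
Almost surely, $g_k$ and $\zeta$ are continuous at $(P_B,\Theta)$. Moreover,
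\[
\EE g_k(P_B,\Theta)=c_{d,k}(\det B)^{\frac1{d+1}}\qquad\text{and}\qquad\EE\zeta(P_B,\Theta)=c_d(\det B)^{\frac1{d+1}},
\]
where $c_{d,k}:=\EE g_k(P,\Theta)$ and $c_d:=\EE\zeta(P,\Theta)$ belong to $(0,\infty]$.
\end{lemma}

\begin{proof}
By the invariance of $\mu$ under translations and under $U_B$, almost every $\Gamma$ has no point on $\bd P_B$, and the axis meets the relative interior of a facet $F$ of $[P_B\cap\Gamma]$. Let $Q_m\to P_B$ and $\Gamma_m=h_m\Gamma$ with $h_m\to\mathrm{id}$. Put $Q_m':=h_m^{-1}Q_m$.

In any bounded set, $Q_m'\cap\Gamma$ eventually agrees with $P_B\cap\Gamma$. Let $H^-$ be the closed half-space below a facet of $[P_B\cap\Gamma]$. As $P_B\cap H^-$ is bounded, the convex sets $Q_m'\cap H^-$ are eventually uniformly bounded. The facet is therefore also a facet of $[Q_m'\cap\Gamma]$ for large $m$. Applying this to the finitely many facets that meet $F$, we see that the two hulls agree near $F$. So $h_mF$ is the facet hit by the axis, and it has the same weight as $F$. Continuity follows.

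For the formulas put $\beta=(\det B)^{-1/(d+1)}$. The map $x\mapsto((\beta B)^{1/2}x',\beta x_d)$ has determinant one, sends $P_B$ to $P$, and multiplies both $g_k$ and $\zeta$ by $\beta$.
\end{proof}

We turn to layers. Since $X^{(1)}=\{x\in X:x\in[X\setminus\{x\}]\}$, peeling preserves inclusions and commutes with invertible affine maps. If $X$ is the intersection of a lattice $\Gamma$ with a convex set, then $X^{(j)}=\Gamma\cap[X^{(j)}]$ for all $j$, by induction.

\begin{lemma}\label{lem:erosion}
There are $C=C(d)$ and $r_0=r_0(\cC)$ such that the following holds. If a convex body $Q$ has volume $V$ and inradius at least $r_0$, then $X=Q\cap\Lambda$ has at least $V/2$ points, and
\[
\#X-\#X^{(j)}\leq CjV^{\theta}\qquad\text{whenever }CjV^\theta\leq V/4.
\]
\end{lemma}

\begin{proof}
For large $r_0$ we have $\#X\geq V/2$, and every hyperplane contains fewer than $V/4$ points of $X$. By induction, the layers in question are $d$-dimensional lattice polytopes, and \eqref{eq:andrews} bounds their vertex numbers.
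\end{proof}

\begin{lemma}[Local comparison]\label{lem:comp}
Let $X$ and $W$ be the intersections of $\Lambda_n$ with convex bodies or paraboloids, and let $Z$ be a closed ball. If $[X]\cap Z\subset[W]$ and $[X^{(i)}]\cap\bd Z\subset[W^{(i)}]$ for all $i\leq j$, then $[X^{(j)}]\cap Z\subset[W^{(j)}]$.
\end{lemma}

\begin{proof}
Suppose that $[X^{(i)}]\cap Z\subset[W^{(i)}]$ for some $i<j$. Let $x$ be an extreme point of the compact convex set $[X^{(i+1)}]\cap Z$. We show that $x\in[W^{(i+1)}]$. For $x\in\bd Z$ this is assumed. Otherwise $x$ is an extreme point of $[X^{(i+1)}]$. It is then a lattice point that is not extreme in $[X^{(i)}]$. As $x\in\interior Z$, it is not extreme in $[X^{(i)}]\cap Z$, nor in the larger set $[W^{(i)}]$. Hence $x\in W^{(i+1)}$.
\end{proof}

\subsection{The affine normal flow}\label{sub:flow}

Call a convex body \emph{smooth} if it has a $C^\infty$ boundary of positive curvature. By B.~Andrews \cite{BAndrews}, the flow from a smooth body $L$ consists of smooth bodies $L_t$, $0\leq t<T(L)$, which shrink to a point as $t\to T(L)$. Their support functions satisfy
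\begin{equation}\label{eq:flow}
\partial_th_{L_t}(u)=-H_{d-1}(x)^{\frac1{d+1}},
\end{equation}
where $x\in\bd L_t$ has outer unit normal $u$.

The flow preserves inclusions and satisfies $(\lambda L)_t=\lambda L_{\lambda^{-2d/(d+1)}t}$. It extends to all convex bodies by approximation, see \cite{BAndrews2}: if smooth bodies $L$ converge to $K$, then $T(L)\to T(K)$ and $L_t\to K_t$ for $t<T(K)$.

The flow commutes with volume-preserving affine maps. A paraboloid $\Pi$ moves by translation along its axis, with speed $H_{d-1}^{1/(d+1)}$ evaluated at the vertex. We denote its position at time $t$ by $\Pi_t$. The standard paraboloid $P$ moves to $P+te_d$.

\section{Proof of Theorems \ref{thm:local} and \ref{thm:speed}}\label{sec:proofparab}

\subsection{Equidistribution along the boundary}

\begin{proof}[Proof of Theorem \ref{thm:local}]
\emph{Step 1 -- the linear part.}
The lattice $A_y\Lambda_n$ is a translate of $a_\eps s_{\nabla f(y)}\bar\Lambda$. By \eqref{eq:alex}, $D_+$ is a countable union of sets on each of which $\|\nabla f(y)-\nabla f(\tilde y)\|\geq c\|y-\tilde y\|$ for some $c>0$. Therefore $\nabla f$ maps absolutely continuous measures on $D_+$ to absolutely continuous measures. Lemma \ref{lem:dyn}(ii) now shows that $(Y,\overline{A_Y\Lambda_n})$ converges in distribution to $(Y,\bar\Theta)$.

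As $\YY\to\XX$ is proper, the laws of $(Y,A_Y\Lambda_n)$ are tight. Pass to a convergent subsequence, and let $\nu_y$ be the conditional law of the second component of the limit, given $Y=y$. Almost every $\nu_y$ has image $\bar\mu$ in $\XX$. The first marginal does not depend on $n$, so Lusin's theorem gives
\begin{equation}\label{eq:young}
\int\chi(y)F(y,A_y\Lambda_n)\,\dint y\longrightarrow\int\chi(y)\int F(y,\cdot\,)\,\dint\nu_y\,\dint y
\end{equation}
for all $\chi\in L^1(D_+)$ and all bounded $F$ that are measurable in the first variable and continuous in the second.

\medskip
\emph{Step 2 -- invariance.}
Fix $b\in\RR^{d-1}$. For almost every $y$, the map $A_{y+\eps b}A_y^{-1}$ sends $x$ to the point with horizontal component $x'-b$ and last coordinate
\[
x_d-\frac{f(y+\eps b)-f(y)-\eps\nabla f(y)\cdot b}{\eps^2}-\frac{\nabla f(y+\eps b)-\nabla f(y)}{\eps}\cdot(x'-b).
\]
By \eqref{eq:alex} this map converges to $u^{B(y)}_{-b}$. Let $F\in C_c(\YY)$ and extend $\chi\in L^1(D_+)$ by zero. The uniform continuity of $F$ and the continuity of translations in $L^1$ give
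\begin{align*}
\int\chi(y)F\big(u_{-b}^{B(y)}A_y\Lambda_n\big)\,\dint y
&=\int\chi(y)F(A_{y+\eps b}\Lambda_n)\,\dint y+o(1)\\
&=\int\chi(y)F(A_y\Lambda_n)\,\dint y+o(1).
\end{align*}
We apply \eqref{eq:young} to both sides and let $b$ and $F$ run through countable dense sets. It follows that $\nu_y$ is $U_{B(y)}$-invariant for almost every $y$.

\medskip
\emph{Step 3 -- conclusion.}
By Lemma \ref{lem:rigid}, $\nu_y=\mu$ almost everywhere, whichever subsequence was chosen. Finally, \eqref{eq:alex} shows that $A_yK\to P_{B(y)}$ for every $y\in D_+$. Together with \eqref{eq:young} this gives the joint convergence.
\end{proof}

\subsection{Definition of the speed and an upper bound}

For $\lambda,v>0$ and an integer $T\geq1$, let $\cB_T(\lambda,v)$ be the set of all $\Gamma\in\XX$ for which there are sets $Z_0,\dots,Z_T$ with
\begin{equation}\label{eq:obstacle}
o\in Z_0,\qquad Z_i\subset\Gamma\cap(P_\lambda-vi\,e_d)\quad(0\leq i\leq T),\qquad Z_i\subset Z_{i+1}^{(1)}\quad(0\leq i<T).
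\end{equation}
In words, a paraboloid rises at speed $v$ and deletes the points it passes, and the origin survives both this and $T$ peeling steps until the paraboloid reaches it.

The sets $Z_i$ can be chosen finite, so $\cB_T(\lambda,v)$ is a Borel set. It decreases in $T$ and increases in $v$. Put
\[
q(\lambda,v):=\bar\mu\Big(\bigcap_{T\geq1}\cB_T(\lambda,v)\Big),\qquad\alpha:=\inf\{v>0:q(1,v)>0\}\in[0,\infty].
\]
The linear map from the proof of Lemma \ref{lem:cont} shows that
\begin{equation}\label{eq:scaling}
q(\lambda,v)=q(1,\lambda^{-\theta}v).
\end{equation}
In this subsection and the next, $X:=P\cap\Theta$.

\begin{lemma}\label{lem:slow}
If $v>\alpha$, then almost surely the distance from $vTe_d$ to $X^{(T)}$ is bounded in $T$.
\end{lemma}

\begin{proof}
Choose $\lambda>1$ with $\lambda^{-\theta}v>\alpha$, so that $q(\lambda,v)>0$. By Lemma \ref{lem:dyn}(i), there is almost surely some $p\in\ZZ^{d-1}$ such that $s_p\bar\Theta\in\cB_T(\lambda,v)$ for all $T$. With $P':=s_{-p}P_\lambda$, it follows that
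\begin{equation}\label{eq:survive}
o\in\big(\bar\Theta\cap(P'-vTe_d)\big)^{(T)}\qquad\text{for all }T.
\end{equation}
Let $R$ be the covering radius of $\Theta$. Since $\lambda>1$, there is $R'=R'(\lambda,p,R)$ such that $P'+z+R'e_d\subset P$ whenever $\|z\|\leq R$. Take a point $x\in\Theta$ within distance $R$ of $(vT+R')e_d$. Then $x+P'-vTe_d\subset P$. Translating \eqref{eq:survive} by $x$ and using monotonicity, we obtain $x\in X^{(T)}$.
\end{proof}

\subsection{A lower bound for the speed}

Let $\xi_T:=\min\{x_d:x\in X^{(T)}\}$, and let $(\,\cdot\,)_+$ denote the positive part.

\begin{lemma}\label{lem:fast}
For all $\lambda\in(0,1)$ and $v>0$,
\[
\limsup_{T\to\infty}\EE\,(v-\xi_T/T)_+\leq v\,(1-\lambda)^{-(d-1)}\,q(\lambda,v).
\]
\end{lemma}

\begin{proof}
\emph{Step 1 -- records.}
For $z\in\RR^{d-1}$ and $k\geq0$ put
\[
m_k(z):=\min_{x\in X^{(k)}}\Big(x_d-\tfrac12\|x'\|^2+\tfrac{1-\lambda}2\|x'-z\|^2\Big).
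\]
The minimum is attained and non-negative, since $X\subset P$. It is non-decreasing in $k$, and $m_k(o)\leq\xi_k$. The group $U_I$ preserves $x_d-\frac12\|x'\|^2$ and translates $x'$. Hence the law of the sequence $(m_k(z))_{k\geq0}$ does not depend on $z$.

Call $k\geq1$ a \emph{record} for $z$ if $m_k(z)-vk$ is negative and smaller than $m_i(z)-vi$ for all $i<k$. The sequence $m_k(z)-vk$ starts at a non-negative value and decreases by at most $v$ in each step. Therefore
\begin{equation}\label{eq:records}
(vT-\xi_T)_+\leq(vT-m_T(o))_+\leq v\cdot\#\{k\leq T:k\text{ is a record for }o\}.
\end{equation}

\medskip
\emph{Step 2 -- a record forces an exceptional slope.}
Fix $T_0\geq1$ and let $k\geq T_0$ be a record for $z$. Let $x\in X^{(k)}$ attain $m_k(z)$ and put
\[
p:=\lambda x'+(1-\lambda)z.
\]
For $0\leq i\leq T_0$ we have $m_{k-i}(z)\geq m_k(z)-vi$. Expanding the squares, we find that every $\tilde x\in X^{(k-i)}$ satisfies
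\[
\tilde x_d-x_d-p\cdot(\tilde x'-x')\geq\tfrac\lambda2\|\tilde x'-x'\|^2-vi.
\]
So the sets $Z_i:=s_p(X^{(k-i)}-x)$ satisfy \eqref{eq:obstacle} for $\Gamma=s_p\bar\Theta$. This means that $p$ belongs to
\[
E:=\{p\in\RR^{d-1}:s_p\bar\Theta\in\cB_{T_0}(\lambda,v)\}.
\]
The point is that $E$ depends neither on $k$ nor on $x$. Since $m_k(z)<vk$, we also have
\[
\|p-z\|\leq\|x'-z\|\leq\rho_k:=\sqrt{2vk/(1-\lambda)}.
\]

\medskip
\emph{Step 3 -- records are rare.}
Keep $k$ fixed. Let $x_1,x_2$ attain $m_k(z_1),m_k(z_2)$, and let $p_1,p_2$ be the corresponding slopes. Adding the two inequalities that express minimality gives $(x_1'-x_2')\cdot(z_1-z_2)\geq0$. Hence
\[
\|p_1-p_2\|\geq(1-\lambda)\|z_1-z_2\|.
\]
The set of all $z$ with $\|z\|\leq R$ for which $k$ is a record is therefore the image of a subset of $E\cap\{\|p\|\leq R+\rho_k\}$ under a map with Lipschitz constant $(1-\lambda)^{-1}$.

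We compare Lebesgue measures and take expectations. Each fixed $p$ lies in $E$ with probability $\bar\mu(\cB_{T_0}(\lambda,v))$, because $s_p$ preserves $\bar\mu$. Dividing by the volume of the ball of radius $R$ and letting $R\to\infty$, we obtain
\[
\mathbb P(k\text{ is a record for }o)\leq(1-\lambda)^{-(d-1)}\,\bar\mu(\cB_{T_0}(\lambda,v))\qquad\text{for }k\geq T_0.
\]
Insert this in \eqref{eq:records}, divide by $T$, and let first $T\to\infty$ and then $T_0\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:speed}]
If $0<v<\alpha$, then \eqref{eq:scaling} gives $q(\lambda,v)=0$ for some $\lambda<1$. By Lemma \ref{lem:fast},
\begin{equation}\label{eq:fast}
\lim_{T\to\infty}\mathbb P(\xi_T>vT)=1\qquad\text{for every }v<\alpha.
\end{equation}

\emph{Step 1 -- $\alpha>0$.}
If $\Gamma\in\cB_1(\frac12,v)$, then $o$ is a convex combination of other points of $\Gamma\cap(P_{1/2}-ve_d)$. So $\Gamma$ has a non-zero point in $(P_{1/2}-ve_d)\cap\{x_d\leq0\}$. This set shrinks to $\{o\}$ as $v\to0$, and therefore $q(\frac12,v)\to0$. For small $v$ the upper limit in Lemma \ref{lem:fast} is thus at most $v/2$. If $\alpha$ were zero, Lemma \ref{lem:slow} would give $\xi_T/T\to0$ almost surely, and the upper limit would be $v$.

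\medskip
\emph{Step 2 -- $\alpha<\infty$.}
Let $0<v<\alpha$ and $Q:=P\cap\{x_d\leq vT\}$, which has volume $V=c\,(vT)^{(d+1)/2}$ with $c=c(d)$. Fix a compact set of lattices of positive measure. By \eqref{eq:fast}, for every large $T$ it contains a lattice $\Gamma$ with $(Q\cap\Gamma)^{(T)}=\emptyset$. Lemma \ref{lem:erosion} forces $CTV^\theta>V/4$. This bounds $v$ by a constant depending only on $d$.

\medskip
\emph{Step 3 -- convergence.}
The lattice $S_\eps\Theta_n=a_\eps\Theta$ has law $\mu$. So $W:=(P\cap\Theta_n)^{(j)}$ has the same law as $S_\eps^{-1}X^{(j)}$, and this law is $U_I$-invariant.

By Lemma \ref{lem:slow}, for $v>\alpha$ the distance from $v\tau e_d$ to $W$ tends to zero in probability. By invariance the same is true for every interior point of $P+\alpha\tau e_d$. By \eqref{eq:fast} and invariance, for $v<\alpha$ and $b\in\RR^{d-1}$ the set $W$ lies in
\[
\{x:x_d\geq b\cdot x'-\tfrac12\|b\|^2+v\tau\}
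\]
with probability tending to one. These half-spaces intersect in $P+\alpha\tau e_d$. For a given compact set inside or outside the limit, finitely many such points or half-spaces suffice, and the theorem follows.
\end{proof}

\section{Proof of Theorems \ref{thm:faces}, \ref{thm:volume} and \ref{thm:layers}}\label{sec:proofmain}

In the first two proofs we rotate the coordinates so that the boundary points of $K$ with a normal orthogonal to $e_d$ form an $\cH^{d-1}$-null set. By Fubini's theorem almost every direction has this property. The lower and upper boundary over $\interior\pi K$ then cover almost all of $\bd K$. The upper one is treated like the lower one, after a rotation. On the lower boundary,
\begin{equation}\label{eq:asgraph}
H_{d-1}(x)^{\frac1{d+1}}\,\cH^{d-1}(\dint x)=(\det B(y))^{\frac1{d+1}}\,\dint y,\qquad x=(y,f(y)).
\end{equation}
We fix a convex body $D\subset\interior\pi K$ and let $f_n$ be the lower boundary function of $K_\Lambda(n)$. Since $K_\Lambda(n)\to K$, we have $f_n\to f$ uniformly near $D$. The gradients $\nabla f_n$ are bounded on $D$ and converge to $\nabla f$ almost everywhere.

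\subsection{Face numbers}

\begin{proof}[Proof of Theorem \ref{thm:faces}]
\emph{Step 1 -- uniform integrability.}
Let $\gamma_n$ be the function on $\bd K_\Lambda(n)$ that equals $\omega_k(F)/(N\cH^{d-1}(F))$ on the relative interior of each facet $F$. Then
\[
N^{-1}f_k(K_\Lambda(n))=\int_{\bd K_\Lambda(n)}\gamma_n\,\dint\cH^{d-1}.
\]
Up to a null set, $\{\gamma_n>s\}$ is a union of facets. If its area is $S$, then Lemma \ref{lem:facets} gives $sS\leq CS^{d/(d+1)}$, so $S\leq Cs^{-(d+1)}$. As $d+1>2$, we conclude that
\begin{equation}\label{eq:L2}
\int_{\bd K_\Lambda(n)}\gamma_n^2\,\dint\cH^{d-1}\leq C.
\end{equation}
The area of $\bd K_\Lambda(n)$ is at most that of $\bd K$, and the area of its part over $D$ converges to that of $\bd K$ over $D$. By \eqref{eq:L2}, the rest of the boundary contributes arbitrarily little if $D$ is large enough.

The lower boundary over $D$ contributes $\int_DG_n(y)\,\dint y$, where $G_n(y):=g_k(A_yK,A_y\Lambda_n)$. Indeed, $A_y$ multiplies horizontal volumes by $N$, so $G_n=\gamma_n\sqrt{1+\|\nabla f_n\|^2}$ almost everywhere. In particular, $G_n$ is bounded in $L^2(D)$.

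\medskip
\emph{Step 2 -- the curved part.}
Theorem \ref{thm:local}, Lemma \ref{lem:cont}, the continuous mapping theorem and the $L^2$-bound give
\[
\int_{D\cap D_+}G_n(y)\,\dint y\longrightarrow c_{d,k}\int_D(\det B(y))^{\frac1{d+1}}\,\dint y.
\]
For a ball the left side is bounded, and Fatou's lemma shows that $c_{d,k}<\infty$.

\medskip
\emph{Step 3 -- the flat part.}
Let $D_1\subset D\cap D_0$ be compact. The set $\nabla f(D_1)$ is compact, and it is a null set because the Jacobian of $\nabla f$ vanishes on $D_1$. So the unit normals of the lower boundary of $K$ over $D_1$ form a compact null set $E$ in the unit sphere.

Let $\cF$ be the family of lower facets of $K_\Lambda(n)$ whose projections meet $D_1$. Their slopes are subgradients of $f_n$ at points of $D_1$, so their unit normals lie within distance $o(1)$ of $E$. Fix $M>0$. By Lemma \ref{lem:facets}, at most $CN/M$ facets have $\|w_F\|>MN^{1/d}$. For the other $F\in\cF$, the points $N^{-1/d}w_F$ are $cN^{-1/d}$-separated and lie within distance $o(1)$ of the compact null set $[0,M]E$. There are therefore $o(N)$ of them.

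Since $M$ is arbitrary, $\#\cF=o(N)$. Lemma \ref{lem:facets} now gives $\sum_{F\in\cF}\omega_k(F)=o(N)$, and hence $\int_{D_1}G_n\to0$. By inner regularity and the $L^2$-bound, $\int_{D\cap D_0}G_n\to0$.

Adding the lower and upper parts, using \eqref{eq:asgraph} and letting $D$ exhaust $\pi K$ completes the proof.
\end{proof}

\subsection{Weighted volumes}

\begin{proof}[Proof of Theorem \ref{thm:volume}]
\emph{Step 1 -- deep points are rarely missed.}
We use the flatness theorem as in \cite{BL}. Let $\nu(x)$ be the outer unit normal at $x\in\bd K$, and let $t>0$ be small. Since a ball rolls freely in $K$, the body contains the ellipsoid with centre $x-t\nu(x)$, semi-axis $t/2$ along $\nu(x)$ and all other semi-axes $c\sqrt t$.

If the centre is not in $K_\Lambda(n)$, then one half of this ellipsoid contains no point of $\Lambda_n$. The width of the ellipsoid in any direction is at most twice that of its half. So there is $w\in\bar\Lambda^*\setminus\{o\}$ with
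\[
n^{1/d}\,t\,\|w\|\leq C\qquad\text{and}\qquad n^{1/d}\sqrt t\,\|w-(w\cdot\nu(x))\nu(x)\|\leq C.
\]
As the Gauss map is bi-Lipschitz, the set of $x$ with $x-t\nu(x)\notin K_\Lambda(n)$ has area at most
\[
C\sum_{0<\|w\|\leq C/(n^{1/d}t)}\big(n^{1/d}\sqrt t\,\|w\|\big)^{-(d-1)}\leq Cn^{-1}t^{-\frac{d+1}2}.
\]
All missed points are at distance $o(1)$ from $\bd K$. Integrating over $t$, we find for $M>0$ and large $n$ that
\begin{equation}\label{eq:deep}
\Vol\big(\{z\in K\setminus K_\Lambda(n):\operatorname{dist}(z,\bd K)>M\eps^2\}\big)\leq C\eps^2M^{-\frac{d-1}2}.
\end{equation}

\emph{Step 2 -- conclusion.}
Let $\eta$ be the area of the part of $\bd K$ that does not lie over $\interior D$. By \eqref{eq:deep}, the missed volume outside $\pi^{-1}D$ is at most
\[
\eps^2\big(CM^{-(d-1)/2}+M\eta+o(1)\big).
\]
The bracket is arbitrarily small if we choose first $M$ and then $D$ large.

Along the lower boundary over $D$, the missed set has weighted volume
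\[
\eps^2\int_D\big(\psi(y,f(y))+o(1)\big)\,\zeta_n(y)\,\dint y,\qquad\zeta_n:=\eps^{-2}(f_n-f).
\]
Here $\zeta_n(y)=\zeta(A_yK,A_y\Lambda_n)$ almost everywhere. Over $D$, small vertical distances to the lower boundary are comparable to distances to $\bd K$. So \eqref{eq:deep} shows that $\zeta_n$ is uniformly integrable on $D$.

By Theorem \ref{thm:local} and Lemma \ref{lem:cont}, the integral converges to
\[
c_d\int_D\psi(y,f(y))(\det B(y))^{\frac1{d+1}}\,\dint y,
\]
and the choice $\psi=1$ shows that $c_d<\infty$. We finish with \eqref{eq:asgraph} as before.
\end{proof}

\subsection{Convex layers}

Theorem \ref{thm:speed} concerns a random lattice. Step 1 below transfers it to the given lattice by moving the paraboloid slightly. The remaining steps follow the usual pattern for monotone approximation schemes \cite{BS}.

\begin{proof}[Proof of Theorem \ref{thm:layers}]
\emph{Step 1 -- from almost every lattice to every lattice.}
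Let $\Pi$ be any paraboloid and let $j\eps^2\to\tau>0$. We claim that there are paraboloids $\Pi^n$ such that $W:=\Pi^n\cap\Lambda_n$ satisfies
\begin{equation}\label{eq:barrier}
[W]\to\Pi\qquad\text{and}\qquad[W^{(j)}]\to\Pi_{\alpha\tau}.
\end{equation}
Since $\Pi$ is the image of $P$ under an element of $\ASL_d(\RR)$, Theorem \ref{thm:speed} shows that $[(\Pi\cap\Theta_n)^{(j)}]\to\Pi_{\alpha\tau}$ in probability.

For every neighbourhood $V$ of the identity in $\ASL_d(\RR)$, the measure $\mu(V\Lambda)$ is bounded away from zero for $\Lambda\in\cC$. Hence there are $g_n\to\mathrm{id}$ such that the convergence holds with $g_n\Lambda$ in place of $\Theta$. Now $n^{-1/d}g_n\Lambda=h_n\Lambda_n$, where $h_n(x)=n^{-1/d}g_n(n^{1/d}x)$ also tends to the identity. The paraboloids $\Pi^n:=h_n^{-1}\Pi$ satisfy \eqref{eq:barrier}.

\medskip
\emph{Step 2 -- a short time step.}
Let $L$ be smooth, $t_1<T(L)$ and $0<\eta<\alpha$. We claim that there is $\tau_0>0$ such that, for $t\leq t_1$, $0<\tau\leq\tau_0$, $j\eps^2\to\tau$ and large $n$,
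\begin{equation}\label{eq:step}
L_{t+(\alpha+\eta)\tau}\cap\Lambda_n\subset(L_t\cap\Lambda_n)^{(j)}\subset L_{t+(\alpha-\eta)\tau}.
\end{equation}
Write $M=L_t$ and $X=M\cap\Lambda_n$. For a unit vector $u$ let $x\in\bd M$ have outer normal $u$, and put $\kappa(u)=H_{d-1}(x)^{1/(d+1)}$.

Fix a small $\delta>0$. Let $\Pi^\pm$ be the paraboloid with vertex $x\pm\delta\tau u$, opening in direction $-u$, whose second fundamental form at the vertex is $1\mp\delta$ times that of $M$ at $x$. It moves with speed $(1\mp\delta)^\theta\kappa(u)$. By Taylor's formula and compactness there are $\rho,\beta>0$, independent of $t$, $u$ and of all small $\tau$, such that the closed ball $Z$ with centre $x$ and radius $\rho$ has the following properties:
\begin{enumerate}
\item[(a)] $M\cap Z\subset\interior\Pi^+$ and $M\cap\bd Z\subset\interior\Pi^+_{\alpha\tau}$;
\item[(b)] $\Pi^-\cap Z\subset\interior M$, and $\Pi^-\cap\bd Z$ has distance more than $\beta$ from $\bd M$;
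\item[(c)] $z\cdot u\leq h_M(u)-\beta$ for all $z\in M\setminus Z$.
\end{enumerate}
Let $W_\pm$ be the sets given by \eqref{eq:barrier} for $\Pi^\pm$.

By (a), for large $n$ we have $[X]\cap Z\subset[W_+]$ and
\[
[X^{(i)}]\cap\bd Z\subset M\cap\bd Z\subset[W_+^{(j)}]\subset[W_+^{(i)}]\qquad(i\leq j).
\]
Lemma \ref{lem:comp} gives $[X^{(j)}]\cap Z\subset[W_+^{(j)}]$. Together with (c), this yields for small $\tau$ that
\begin{equation}\label{eq:up}
\limsup_{n\to\infty}h_{[X^{(j)}]}(u)\leq h_M(u)-\tau\big(\alpha(1-\delta)^\theta\kappa(u)-\delta\big).
\end{equation}

For the opposite bound, Lemma \ref{lem:erosion} shows that the first $j$ steps remove at most $C\tau n$ points from $X$. Every cap of $M$ of height $\beta$ contains at least $cn$ points of $X$, with $c$ depending on $\beta$. So for small $\tau$ the set $X^{(j)}$ meets every such cap. Consequently $[X^{(j)}]$ contains all points of $M$ at distance at least $\beta$ from $\bd M$. By (b), for large $n$ we have $[W_-]\cap Z\subset[X]$ and
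\[
[W_-^{(i)}]\cap\bd Z\subset[W_-]\cap\bd Z\subset[X^{(j)}]\subset[X^{(i)}]\qquad(i\leq j).
\]
Lemma \ref{lem:comp} gives $[W_-^{(j)}]\cap Z\subset[X^{(j)}]$. For small $\tau$ the vertex of $\Pi^-_{\alpha\tau}$ lies in $\interior Z$, and so
\begin{equation}\label{eq:down}
\liminf_{n\to\infty}h_{[X^{(j)}]}(u)\geq h_M(u)-\tau\big(\alpha(1+\delta)^\theta\kappa(u)+\delta\big).
\end{equation}

The support functions are uniformly Lipschitz, so \eqref{eq:up} and \eqref{eq:down} hold uniformly in $u$. By \eqref{eq:flow},
\[
h_{L_{t+s}}(u)=h_M(u)-s\kappa(u)+O(s^2),
\]
and $\kappa$ is bounded away from zero and infinity. Choose $\delta$ small in terms of $\eta$, and then $\tau_0$ small. For large $n$ we get $L_{t+(\alpha+\eta)\tau}\subset[X^{(j)}]\subset L_{t+(\alpha-\eta)\tau}$. Since $X^{(j)}=\Lambda_n\cap[X^{(j)}]$, this proves \eqref{eq:step}.

\medskip
\emph{Step 3 -- iteration.}
Let $t>0$ and $(\alpha+\eta)t<T(L)$. Divide $[0,t]$ into finitely many equal intervals of length at most $\tau_0$, and split $\lfloor t\eps^{-2}\rfloor$ accordingly. Repeated use of \eqref{eq:step} and of the monotonicity of peeling gives, for large $n$,
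\[
L_{(\alpha+\eta)t}\cap\Lambda_n\subset(L\cap\Lambda_n)^{(\lfloor t\eps^{-2}\rfloor)}\subset L_{(\alpha-\eta)t}.
\]
Letting $\eta\to0$ proves the first assertion for smooth bodies. It also shows that $\liminf\eps^2\ell(L\cap\Lambda_n)\geq T(L)/\alpha$.

\medskip
\emph{Step 4 -- the last layers and general bodies.}
Let $r>0$. Since $L_t$ shrinks to a point, there is $t<T(L)/\alpha$ such that, for large $n$, the points left after $\lfloor t\eps^{-2}\rfloor$ steps lie in a fixed ball $Z$ of radius $r$.

By scaling, $Z$ lies in the interior of a paraboloid $\Pi$ with $\Pi_{\alpha\tau}\cap Z=\emptyset$ for $\tau=Cr^{2d/(d+1)}$, where $C=C(d)$. By \eqref{eq:barrier} and monotonicity, $\lceil\tau\eps^{-2}\rceil$ further steps remove all points of $Z\cap\Lambda_n$. Letting $r\to0$, we obtain $\limsup\eps^2\ell(L\cap\Lambda_n)\leq T(L)/\alpha$.

Finally, an arbitrary convex body $K$ can be approximated by smooth bodies from inside and from outside. Peeling preserves inclusions, and $K_t$ and $T(K)$ are the limits of the corresponding quantities for the approximating bodies. Both assertions therefore extend to $K$.
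\end{proof}

\end{document}
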